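\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frako}{\mathfrak{o}}
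\newcommand{\Ebar}{\overline{E}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rig}{rig}

\begin{document}

\title{An integral Langlands correspondence for $F$-crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove analogues of Serre's modularity conjecture and of the theorem $R=\TT$ for $\GL(n)$ over a global function field of characteristic $p>n$, with $p$-adic coefficients. The residual objects are $F$-zips with connection, having Hodge weights $0,\dots,n-1$ and nonzero Kodaira--Spencer maps. Under explicit hypotheses, the ring classifying deformations of such an object to $F$-crystals is a finite flat complete intersection, and is a local factor of the Hecke algebra of cusp forms. This refines Abe's correspondence for overconvergent $F$-isocrystals to a statement which sees $p$-torsion.
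\end{abstract}

\maketitle

The Langlands correspondence for $\GL(n)$ over a global function field of characteristic $p$ matches cuspidal automorphic representations with irreducible lisse $\overline{\QQ}_\ell$-sheaves when $\ell\neq p$ \cite{lafforgue}, and with irreducible overconvergent $F$-isocrystals when $\ell=p$ \cite{abe}. The versions of Drinfeld's lemma in \cite{kedlaya-drinfeld, kedlaya-xu} are steps towards carrying the second statement over to other groups. In one respect, however, the $p$-adic theory is behind the $\ell$-adic theory already for $\GL(n)$. The Hecke algebra is defined over $\ZZ$, so it can be completed at any prime. At $\ell\neq p$, one describes the completion using deformation rings of Galois representations. At $\ell=p$, Galois representations account only for slope $0$, while an isocrystal has no reduction modulo $p$.

Here is the simplest instance of the description which we obtain. Let $p$ be odd, let $Q\in\FF_p[t]$ be squarefree of degree $4$, and consider cusp forms for $\mathrm{PGL}(2)$ over $\FF_p(t)$ of level $Q$. Consider the systems of Hecke eigenvalues $(a_x)$ in $\overline{\FF}_p$ for which some, but not all, of the $a_x$ vanish. These correspond bijectively to the polynomials $h\in\overline{\FF}_p[t]$ which are prime to $Q$, are squarefree as binary forms of degree $p-1$, and satisfy
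\[
\calC\left(\frac{dt}{Qh^2}\right)=\frac{dt}{Q},
\]
where $\calC$ is the $\overline{\FF}_p$-linear extension of the Cartier operator. The eigenvalue $a_x$ is the product of the values of $h$ at the geometric points above $x$. Moreover, $h$ is the Hasse invariant of a connection of rank $2$ carrying a Frobenius structure, and the corresponding local factor of the Hecke algebra is the deformation ring of this object (Example~\ref{E:four points}).

In this paper we prove results of this kind on any hyperbolic curve and in any rank $n<p$. We work on the product of the curve with the spectrum of a coefficient ring, equipped with the partial Frobenius of the curve. The part of a residual Galois representation is played by a \emph{regular $F$-zip} (Definition~\ref{D:zip}), and that of its deformations by \emph{regular $F$-crystals} (Definition~\ref{D:crystal}). The main statements are the following.
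\begin{itemize}
\item
The Hecke eigenvalues of a regular $F$-zip, with coefficients in an arbitrary field of characteristic $p$, are algebraic over $\FF_p$ (Theorem~\ref{T:algebraic}). This is a counterpart at $\ell=p$ of de Jong's finiteness conjecture.
\item
Every regular $F$-zip which is \emph{adequate} (Definition~\ref{D:adequate}) is modular, with no auxiliary level. Its deformation ring $R$ is a finite flat complete intersection and a quotient of the Hecke algebra $\TT$ (Theorems~\ref{T:finite flat} and~\ref{T:modular}).
\item
The map $\TT_\frakm\to R$ is an isomorphism if $n=2$, or if no two consecutive Hasse invariants vanish at the same place, or if the $F$-zip is an oper (Theorem~\ref{T:R=T}). This is our main result.
\item
Adequacy is automatic for opers once $p>(n+1)^2/4$. For $p$ larger than an explicit bound, it reduces to an elementary condition in rank $2$, and in any rank when the Hasse invariants have distinct simple zeros (\S\ref{sec:examples}). In the last case we get a criterion for modularity which involves only line bundles and the Cartier operator (Corollary~\ref{C:criterion}).
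\end{itemize}

The plan of the proof comes from de Jong \cite{dejong} (see also \cite{kw}): one presents $R$ with as many relations as generators, and then shows that $R/pR$ is finite. For $\ell\neq p$ the second step uses automorphic forms. Here it follows from an estimate on the Cartier operator, which is an equicharacteristic relative of the slope inequality of Drinfeld--Kedlaya \cite{dk}. Automorphic forms enter only afterwards, through Abe's theorem.

The closest precedent is Mochizuki's theory \cite{mochizuki}. In rank $2$, our opers give nilpotent admissible indigenous bundles, and he lifts the ordinary ones among these to crystalline objects with unramified coefficients. Related liftings come from the Higgs--de Rham flow \cite{lsz}; Yang--Zuo \cite{yang-zuo} combine these with the Langlands correspondence in rank $2$ on the line with four punctures. Abe--Yu \cite{abe-yu} realize $F$-isocrystals as the fixed points of a self-map of a rigid analytic moduli space. Our presentation of $R$ is an integral, local version of that picture, and as they do we use weights to see that the fixed points in characteristic $0$ are reduced. We know of no earlier identification of a deformation ring of $F$-crystals with a Hecke algebra.

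We do not treat all maximal ideals of $\TT$. Our methods require generic slopes $0,\dots,n-1$ and unipotent local monodromy. Even then, the lattice which we attach to a cusp form (Theorem~\ref{T:lattice}) may have its Hodge type jump at finitely many points, and we do not develop deformation theory in that case. For this reason the sufficient and the necessary conditions in Corollary~\ref{C:criterion} differ by a nonvanishing condition. We also do not consider groups other than $\GL(n)$.

\section{Hasse systems}

We start with the objects of rank $1$ which record Hecke eigenvalues modulo $p$.

\begin{defn}
Fix an integer $n\geq2$ and a prime $p>n$. Let $X$ be a smooth projective connected curve over $\FF_p$, of genus $g$, whose field of constants has degree $f$. Let $D$ be a reduced effective divisor on $X$, possibly empty, and put $U:=X\setminus D$ and $\Omega:=\Omega^1_X(D)$. Let $\chi$ be the degree of $\Omega$ over the field of constants; we assume $\chi>0$. For a closed point $x$, let $\deg x$ be its degree over $\FF_p$ and put $q_x:=p^{\deg x}$.

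Let $k$ be a finite field of degree divisible by $f$ over $\FF_p$, and put $W:=W(k)$. Fix a smooth projective lift of $(X,D)$ over $\ZZ_p$. For a $W$-algebra $A$, let $X_A$ be the base change of this lift from $\ZZ_p$ to $A$. When $pA=0$, let $\varphi\colon X_A\to X_A$ be the product of the absolute Frobenius of $X$ and the identity of $A$.

The curve $X_k$ has $f$ components, which $\varphi$ permutes cyclically. By a \emph{point} of $X_k$ we mean a geometric point. The map $\varphi$ has ramification index $p$ at each point, and it cyclically permutes the points above any closed point of $X$.
\end{defn}

\begin{defn}
A \emph{coordinate} on an open subset of $X$, or of its lift, is a function $t$ which defines $D$ there and for which $dt/t$ generates $\Omega$. Put $\delta:=t\,d/dt$. When $pA=0$, we have $\calO=\bigoplus_{a=0}^{p-1}t^a\varphi(\calO)$ on $X_A$, and the Cartier operator is
\[
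\calC\Bigl(\sum_a t^a\varphi(w_a)\frac{dt}{t}\Bigr)=w_0\frac{dt}{t}.
\]
For a line bundle $N$, it induces an $A$-linear map from rational sections of $\varphi^*N\otimes\Omega$ to rational sections of $N\otimes\Omega$. It carries the residue at $z$ to the residue at $\varphi(z)$. We always give $\varphi^*N$ its canonical connection.
\end{defn}

\begin{defn}
Let $A$ be a noetherian local $k$-algebra. A \emph{Hasse system} over $A$ consists of line bundles $M_1,\dots,M_{n-1}$ on $X_A$ and maps $h_j\colon\varphi^*M_j\to M_j$ which are nonzero on each component of the closed fiber. Put $M_0=M_n=\calO$ and $h_0=h_n=1$, and set
\[
L_i:=M_{i+1}\otimes M_i^{-1},\qquad N_i:=L_{i-1}\otimes L_i^{-1},\qquad r_i:=\frac{h_{i-1}h_{i+1}}{h_i^2}.
\]
Thus $r_i$ is a rational map $N_i\to\varphi^*N_i$.

For a closed point $x\in U$, the $(\deg x)$-th iterate of $h_j$ acts on the restriction of $M_j$ to $x\times\operatorname{Spec}A$ by a $\varphi$-invariant scalar $a_{x,j}\in A$. We call these scalars the \emph{eigenvalues} of the system. When $A=k$, we have $a_{x,j}=0$ if and only if $h_j$ has a zero above $x$. In this case we call the system \emph{separated} if there are no $x,j$ with $a_{x,j}=a_{x,j+1}=0$; for $n=2$ this is no condition. We also define the $k$-vector spaces
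\[
\calK_i:=\{\theta\in H^0(X_k,N_i\otimes\Omega)\colon \calC(r_i\theta)=\theta\}\qquad(i=1,\dots,n-1).
\]
A nonzero element of $\calK_i$ is nonzero on every component.
\end{defn}

\begin{lemma}\label{L:chebotarev}
Suppose that $A$ is finite. Two Hasse systems over $A$ with the same eigenvalues are isomorphic over some dense open subset of $X$.
\end{lemma}
\begin{proof}
Over an open subset $V$ on which $h_j$ is invertible, $(M_j,h_j)$ is equivalent to a character $\pi_1(V)\to A^\times$ \cite[Proposition~4.1.1]{katz-modular}. Its value on the geometric Frobenius at $x$ is $a_{x,j}$. Now apply the Chebotarev density theorem.
\end{proof}

\begin{lemma}\label{L:maximal}
For a Hasse system over $k$, suppose that the zeros of $h_j$ have order at most $p-2$. Then $M_j$ contains every $h_j$-stable coherent sheaf of rational sections of $M_j$.
\end{lemma}
\begin{proof}
After adding $M_j$, we may assume that the sheaf is $M_j(Z)$ with $Z\geq0$. Stability means that $\ord_z h_j\geq pZ(\varphi(z))-Z(z)$ for all $z$. If we choose $z$ to maximize $Z(\varphi(z))$, the right side is at least $(p-1)\max Z$. Hence $Z=0$.
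\end{proof}

\begin{lemma}\label{L:no poles}
For a Hasse system over $k$, let $x$ be a closed point of $X$ above which $h_i$ has no zero. If $x\in U$, assume also that $h_{i-1}h_{i+1}$ has a zero above $x$. Then any rational section $\theta$ of $N_i\otimes\Omega$ with $\calC(r_i\theta)=\theta$ is regular above $x$.
\end{lemma}
\begin{proof}
The map $r_i$ is regular above $x$. If the poles of $\theta$ above $x$ exceed logarithmic poles by at most $m$, then those of $\calC(r_i\theta)$ do so by at most $\lfloor m/p\rfloor$. So $\theta$ has at worst logarithmic poles, which settles the case $x\in D$. If $x\in U$, the relation $\Res_{\varphi(z)}\theta=r_i(z)\Res_z\theta$ holds around the cycle of points above $x$. As one of the $r_i(z)$ vanishes, so do all the residues.
\end{proof}

\begin{lemma}\label{L:multiplicity one}
For a Hasse system over $k$, let $\theta\in\calK_i$ be nonzero. On each component, put $e:=\deg(N_i\otimes\Omega)$, and suppose either that $e=0$ or that there are more than $2g-2+2e$ points outside $D$ at which $r_i$ has a double pole and $\theta$ does not vanish. Then $\calK_i=k\theta$.
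\end{lemma}
\begin{proof}
Let $w\theta\in\calK_i$. On each component, the function $w$ has at most $e$ poles, so $dw$ is either zero or has at most $2g-2+2e$ zeros. If $e=0$ then $dw=0$. Otherwise, at each of the indicated points both $r_i\theta$ and $wr_i\theta$ have residue $0$, because their images under $\calC$ are regular. Hence $dw$ vanishes at these points, and again $dw=0$. We may therefore write $w=\varphi(w')$. Then $w\theta=\calC(\varphi(w')r_i\theta)=w'\theta$, so $w=\varphi(w)$ and $w\in k$.
\end{proof}

\section{Regular $F$-zips}

We next define our residual objects. They are $F$-zips in the sense of \cite{mw}, with a connection obeying Katz's formula for the $p$-curvature \cite[Theorem~3.2]{katz-curvature}. This combination of structures appears in \cite{drinfeld, shen}.

\begin{defn}\label{D:zip}
Let $A$ be a noetherian local $k$-algebra. A \emph{regular $F$-zip} over $A$ is a vector bundle $E$ of rank $n$ on $X_A$ with the following data.
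\begin{enumerate}
\item[(a)]
An $A$-linear connection $\nabla\colon E\to E\otimes\Omega$ and a horizontal trivialization of $\det E$.
\item[(b)]
A flag $E=\Fil^0\supset\cdots\supset\Fil^n=0$ with invertible quotients $L_i=\Fil^i/\Fil^{i+1}$, such that $\nabla\Fil^i\subseteq\Fil^{i-1}\otimes\Omega$. The induced \emph{Kodaira--Spencer maps} $\theta_i\colon L_i\to L_{i-1}\otimes\Omega$, for $0<i<n$, must be nonzero on each component of the closed fiber.
\item[(c)]
A horizontal flag $0=C_{-1}\subset\cdots\subset C_{n-1}=E$ and horizontal isomorphisms $\varphi^*L_i\cong C_i/C_{i-1}$, whose product respects the trivialization of $\det E$. The $p$-curvature must induce the maps $-\varphi^*\theta_i$ on the graded pieces.
\end{enumerate}
We call $E$ an \emph{oper} if all of the $\theta_i$ are isomorphisms. The \emph{Hasse invariants} of $E$ are the maps
\[
h_j\colon\varphi^*M_j\cong\det C_{j-1}\longrightarrow M_j:=\det(E/\Fil^j).
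\]
\end{defn}

\begin{lemma}\label{L:generic}
Let $E$ be a regular $F$-zip over $A$.
\begin{enumerate}
\item[(a)]
The $(M_j,h_j)$ form a Hasse system. The $h_j$ are invertible at any point of $D$ at which all of the $\theta_i$ are.
\item[(b)]
Where all of the $h_j$ are invertible, $E$ is the direct sum of the line bundles $\Fil^i\cap C_i$. The $i$-th of these is identified with both $\varphi^*L_i$ and $L_i$, and the two identifications differ by $h_{i+1}/h_i$. In terms of horizontal generators $c_i$ of the $\varphi^*L_i$,
\begin{equation}\label{eq:miura}
\nabla c_0=0,\qquad \nabla c_i=r_i\theta_i\,c_{i-1}.
\end{equation}
\item[(c)]
For a connection of the form \eqref{eq:miura}, the condition on the $p$-curvature is equivalent to the equations $\calC(r_i\theta_i)=\theta_i$.
\end{enumerate}
In particular, $E$ is generically determined by its Hasse system and the $\theta_i$.
\end{lemma}
\begin{proof}
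At a generic point of the closed fiber, let $v$ span $\Fil^{n-1}$. Then $\Fil^j$ has the basis $v,\nabla_\delta v,\dots,\nabla_\delta^{n-1-j}v$. In particular $v$ is a cyclic vector, and so is its image in $E/C_{j-1}$, which has rank $n-j$. Hence $\Fil^j\to E/C_{j-1}$ is bijective; that is, $h_j\neq0$. At a point of $D$, make the same argument with the residue acting on the fiber. This proves (a).

For (b), the flags are opposite, and $\nabla$ maps $\Fil^i\cap C_i$ into $(\Fil^{i-1}\cap C_i)\otimes\Omega$. The component of $\nabla c_i$ along $c_i$ is zero, and the other component is computed by $\theta_i$.

For (c), write $r_i\theta_i=w\,dt/t$ with $w=\sum_a t^a\varphi(w_a)$. Modulo $C_{i-2}$, we have
\[
(\nabla_\delta^p-\nabla_\delta)c_i=(\delta^{p-1}w-w)c_{i-1}=-\varphi(w_0)c_{i-1}.\qedhere
\]
\end{proof}

The following converse uses the local modification by which one passes from a solution of the Bethe equations to an oper; compare \cite{mv}.

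\begin{lemma}\label{L:construct}
Take a Hasse system over $k$ for which $h_1\cdots h_{n-1}$ has simple zeros, none of them on $D$. For each $i$, let $\theta_i\in\calK_i$ be a nonzero element which does not vanish at any zero of $h_i$. Then these data arise from a regular $F$-zip.
\end{lemma}
\begin{proof}
Away from the zeros of the $h_j$, define $E$ by Lemma~\ref{L:generic}(b). Let $z$ be a zero of $h_j$. Then $r_j\theta_j$ has a double pole with residue $0$ at $z$, the forms $r_{j\pm1}\theta_{j\pm1}$ vanish at $z$, and the other $r_i\theta_i$ are regular. Choose a function $y$ with a simple pole at $z$ such that $r_j\theta_j+dy$ is regular. Extend $E$ across $z$ using the basis in which $c_j$ is replaced by $c_j':=c_j+yc_{j-1}$. The connection is regular because
\[
\nabla c'_j=(r_j\theta_j+dy)c_{j-1}+y\,r_{j-1}\theta_{j-1}c_{j-2},\qquad
\nabla c_{j+1}=r_{j+1}\theta_{j+1}(c_j'-yc_{j-1}).
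\]
Extend both flags by saturation. The quotient $C_i/C_{i-1}$ is generated by $c_i$. The quotient $\Fil^i/\Fil^{i+1}$ is generated by $yc_{j-1}$ for $i=j-1$, by $y^{-1}c_j$ for $i=j$, and by $c_i$ otherwise. So it equals $L_i$. The remaining conditions can be checked generically.
\end{proof}

\begin{lemma}\label{L:degrees}
Let $E$ be a regular $F$-zip over $k$. On each component, put $d_j:=-\deg M_j$ and $e_i:=\deg(N_i\otimes\Omega)$. Then
\[
0\leq d_j\leq\frac{j(n-j)}{2}\chi,\qquad \sum_i e_i\leq(n-1)\chi,\qquad\sum_i(n-i)e_i\leq\frac{n(n-1)}{2}\chi .
\]
If $h_j$ has a zero, then $d_j>0$ on every component; otherwise $d_j=0$ on every component.
\end{lemma}
\begin{proof}
The number of zeros of $h_j$ on a component $s$ is $z(s)=pd_j(\varphi(s))-d_j(s)$. Hence $(p^f-1)d_j(s)=\sum_{m=0}^{f-1}p^mz(\varphi^m(s))$, which gives the assertions about the sign of $d_j$. Next, $e_i=\chi+d_{i-1}-2d_i+d_{i+1}$ is nonnegative because $\theta_i\neq0$. So $d_j-j(n-j)\chi/2$ is a convex function of $j$ which vanishes at $0$ and $n$. Finally, the two sums equal $(n-1)\chi-d_1-d_{n-1}$ and $n(n-1)\chi/2-nd_1$.
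\end{proof}

\begin{defn}\label{D:adequate}
A regular $F$-zip over $k$ is \emph{adequate} if it satisfies the following conditions.
\begin{enumerate}
\item[(a)]
Each $h_j$ has a zero, and no $\theta_i$ has a zero on $D$.
\item[(b)]
At each point $z$, we have $\ord_z h_j\leq p-2$ for all $j$, and $\sum_i(n-i)\ord_z\theta_i<p$.
\item[(c)]
Each $\calK_i$ has dimension $1$.
\end{enumerate}
Condition (a) excludes Eisenstein objects and makes $D$ the exact level. By Lemma~\ref{L:generic}(a), it forces the zeros of the $h_j$ to lie above $U$.
\end{defn}

\begin{lemma}\label{L:generated}
Let $A$ be an artinian local $k$-algebra with residue field $k$, and let $E$ be a regular $F$-zip over $A$ with adequate reduction. Then $E^\vee$ is the smallest $\nabla$-stable submodule of itself containing $L_0^\vee$.
\end{lemma}
\begin{proof}
By Nakayama's lemma we may assume $A=k$. Let $G$ be the submodule in question and let $\lambda$ be a local generator of $L_0^\vee$. The span of $\lambda,\dots,\nabla_\delta^{n-1}\lambda$ has colength $\sum_i(n-i)\ord_z\theta_i$ at $z$. So $\det G=\calO(-Z)$, where $Z$ is disjoint from $D$ and has multiplicities less than $p$. This ideal is stable under differentiation, so $Z=0$.
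\end{proof}

\section{Algebraicity of eigenvalues}

We now show that the eigenvalues of a regular $F$-zip cannot move in a family of characteristic $p$. No adequacy hypothesis is needed.

\begin{theorem}\label{T:algebraic}
Let $L$ be any field containing $k$. The eigenvalues of a regular $F$-zip over $L$ are algebraic over $k$.
\end{theorem}
\begin{proof}
We may assume that $L$ is finitely generated over $k$. It is then enough to show that $v(a_{x,j})\geq0$ for every discrete valuation $v$ of $L$. Let $\frako$ be the valuation ring and $\varpi$ a uniformizer. As $X_\frako$ is regular, we can extend each $M_j$ to a line bundle on it. For each component $s$, let $v_s$ denote the order of vanishing along its special fiber. Put $b_j:=\sum_s v_s(h_j)$, so that $b_0=b_n=0$.

The Cartier operator is $L$-linear and preserves integral sections. The equation $\calC(r_i\theta_i)=\theta_i$ therefore gives
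\[
v_{\varphi(s)}(\theta_i)\geq v_s(r_i)+v_s(\theta_i).
\]
All of these terms are finite, so we may sum over $s$ and cancel to get $b_{i-1}-2b_i+b_{i+1}\leq0$. The sequence $(b_j)$ is thus concave, and so $b_j\geq0$ for all $j$.

Since $h_j$ is regular on $X_L$, the map $\varpi^{-v_s(h_j)}h_j$ is regular on the whole of the component $s$ of $X_\frako$. Each component contains $(\deg x)/f$ of the geometric points above $x$. Hence $v(a_{x,j})\geq b_j(\deg x)/f\geq0$.
\end{proof}

\section{Regular $F$-crystals}\label{sec:crystals}

We turn to the objects which deform regular $F$-zips. It would be too restrictive to lift the Hodge filtration. Instead we keep only the lattice $\sum_i p^{-i}\Fil^i$, as in the work of Ogus \cite{ogus}. To allow torsion coefficients, we encode this lattice by a torsor under a display group \cite{lau}.

\begin{hypothesis}
In \S\ref{sec:crystals}, $A$ is a complete noetherian local $W$-algebra with finite residue field. We regard $X_A$ as a formal scheme whenever we use local lifts of Frobenius; by Grothendieck's existence theorem, this does not affect coherent sheaves or connections. Matrices have rows and columns indexed by $0,\dots,n-1$.
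\end{hypothesis}

\begin{defn}\label{D:gauge}
Put $\mu:=\diag(1,p,\dots,p^{n-1})$ and $\gamma^\flat:=\mu\gamma\mu^{-1}$, so that $\gamma^\flat_{ij}=p^{i-j}\gamma_{ij}$. Define
\[
\fraka:=\{\gamma\in M_n(\ZZ_p)\colon \gamma^\flat\in M_n(\ZZ_p)\},\qquad
\frakb:=\{\Gamma\in M_n(\ZZ_p)\colon p\Gamma^\flat\in M_n(\ZZ_p)\}.
\]
Then $\fraka$ is a ring and $\frakb$ is an $\fraka$-bimodule containing $\fraka$. Let $\calG$ be the smooth group scheme over $\ZZ_p$ of units of $\fraka$ of determinant $1$. A superscript $0$ will indicate trace $0$.

A \emph{gauge} over $A$ is a $\calG$-torsor on $X_A$, together with a section $\Gamma$ of $\frakb^0\otimes\Omega$ for each local trivialization, transforming by $\Gamma\mapsto\gamma^{-1}\Gamma\gamma+\gamma^{-1}d\gamma$. The matrices $\gamma$ and $\Gamma$ define a vector bundle with connection $(E,\nabla)$. The matrices $\gamma^\flat$ and $p\Gamma^\flat$ define a vector bundle with $p$-connection $(E^\flat,\nabla^\flat)$. Both have trivial determinant, and $\mu$ defines a map $E\to E^\flat$.

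If $A$ is flat over $W$, a gauge is the same as a pair of bundles $E\subset E^\flat$ locally in relative position $\mu$, with a connection on $E$ having trivialized determinant, such that $p\nabla$ preserves $E^\flat$.

If $pA=0$, then $\gamma$ and $\gamma^\flat$ are a lower and an upper triangular matrix with the same diagonal. Likewise $\Gamma$ vanishes above the superdiagonal, $p\Gamma^\flat$ vanishes below it, and the two agree on it. There are no other relations apart from those on the determinant and trace. So a gauge consists of a connection with a flag $\Fil^\bullet$ satisfying Griffiths transversality, a Higgs bundle $(E^\flat,\nabla^\flat)$ with an increasing flag lowered by $\nabla^\flat$, and an isomorphism of their graded Higgs bundles.
\end{defn}

\begin{defn}\label{D:pullback}
We attach to a gauge a second vector bundle with connection, denoted $\varphi^*E^\flat$, by the gluing method of Faltings \cite{faltings}. Locally, choose a coordinate $t$ and a lift $\varphi$ of Frobenius over $\ZZ_p$ with $\varphi(t)\in t^p(1+p\calO)$, and extend $\varphi$ linearly over $A$. The map $p^{-1}\varphi^*$ is defined on $\Omega$. Give $\varphi^*E^\flat$ the connection with matrix $(p^{-1}\varphi^*)(p\Gamma^\flat)$. For two lifts $\varphi_1,\varphi_2$, glue by
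\begin{equation}\label{eq:taylor}
\varphi_1^*v\longmapsto\sum_{m\geq0}w^m\,\varphi_2^*\Bigl(\frac{(\nabla^\flat_\delta)^m}{m!}v\Bigr),\qquad w:=\frac1p\log\frac{\varphi_1(t)}{\varphi_2(t)}.
\end{equation}

To make sense of this, first take $A$ flat over $W$. Then $E\subseteq E^\flat\subseteq p^{1-n}E$, so $(\nabla^\flat_\delta)^m=p^m\nabla_\delta^m$ maps $E^\flat$ into $p^{m-n+1}E^\flat$. For $m\geq p$, the valuation of $p^{m-n+1}/m!$ is at least $p-n>0$ and tends to infinity. So the terms of \eqref{eq:taylor} are integral, tend to $0$, and are divisible by $p$ for $m\geq n$. After inverting $p$, the series is the usual Taylor isomorphism, so it is horizontal, independent of $t$, and transitive.

The same divisibilities hold when the coordinates of $\Gamma$ and their derivatives are indeterminates. The terms are thus given by universal polynomials over $\ZZ_p$, which we use to define them for general $A$. The required identities follow from the flat case, since $\Gamma$ and $\gamma$ lift locally to a flat coefficient ring.
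\end{defn}

\begin{defn}\label{D:crystal}
A \emph{regular $F$-crystal} over $A$ is a gauge with a horizontal isomorphism $F\colon\varphi^*E^\flat\cong E$ of determinant $1$, whose Kodaira--Spencer maps are nonzero on each component of the closed fiber. If $A$ is flat over $W$, then $E$ is a logarithmic $F$-crystal with coefficients in $A$ and Hodge weights $0,\dots,n-1$.
\end{defn}

The next lemma is a case of the Cartier transform of \cite{ov}.

\begin{lemma}\label{L:cartier}
If $pA=0$, then regular $F$-crystals over $A$ are equivalent to regular $F$-zips over $A$.
\end{lemma}
\begin{proof}
Modulo $p$, the map \eqref{eq:taylor} is a truncated exponential of the Higgs field. Thus $E^\flat\mapsto\varphi^*E^\flat$ is a functor from Higgs bundles with a flag lowered by the Higgs field, having graded pieces $L_i$, to connections with a horizontal flag having graded pieces $\varphi^*L_i$. We check locally that it is an equivalence, taking $\varphi(t)=t^p$.

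On $\varphi^*E^\flat$ we have $\nabla_\delta=\delta+\varphi^*\nabla^\flat_\delta$, and the two summands commute. Hence $\nabla_\delta^p=\delta$, so $E^\flat=\ker\nabla_\delta^p$ and the $p$-curvature is $-\varphi^*\nabla^\flat_\delta$.

Conversely, take $E$ with such a flag, and put $\Psi:=\nabla_\delta^p-\nabla_\delta$. Then $\nabla':=\nabla_\delta^p$ is a connection with $(\nabla')^p-\nabla'=\Psi^p=0$. It is therefore diagonalizable, and formation of its kernel is exact along the flag. On $\varphi^*L_i$ it is the canonical connection. So $E^\flat:=\ker\nabla'$ is a successive extension of the $L_i$, and $\varphi^*E^\flat\to E$ is an isomorphism. We equip $E^\flat$ with the Higgs field $-\Psi$.

Under this equivalence, the condition on the $p$-curvature in Definition~\ref{D:zip} says that the graded Higgs fields of $E$ and $E^\flat$ agree. Now apply the last paragraph of Definition~\ref{D:gauge}.
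\end{proof}

\begin{defn}\label{D:traces}
For a regular $F$-crystal, the integral matrix $p^{-j(j-1)/2}\wedge^j\mu$ defines a map $\beta_j\colon\wedge^jE\to\wedge^jE^\flat$. For a local lift $\varphi$, put
\[
F_j:=(\wedge^jF)\circ\varphi^*\beta_j\colon\varphi^*\wedge^jE\to\wedge^jE.
\]
For each closed point $x\in U$, fix a lift $\varphi$ near $x$ and restrict to the Teichm\"uller lift of $x$. The trace of the $(\deg x)$-th iterate of $F_j$ is then an element $a_{x,j}\in A$.

If $pA=0$, then $F_j$ is the composition $\varphi^*\wedge^jE\to\varphi^*M_j\cong\det C_{j-1}\to\wedge^jE$, so we recover the eigenvalues of the Hasse system. If $A$ is flat over $W$, then $q_x^{j(j-1)/2}a_{x,j}$ is the trace of the Frobenius at $x$ on $\wedge^jE$.
\end{defn}

\section{Deformation rings}

We now count generators and relations, and combine the count with Theorem~\ref{T:algebraic}.

\begin{hypothesis}\label{H:residual}
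Until the end of \S\ref{sec:modularity}, let $\Ebar$ be an adequate regular $F$-zip over $k$.
\end{hypothesis}

\begin{lemma}\label{L:presentation}
The functor of deformations of $\Ebar$ to regular $F$-crystals, over artinian local $W$-algebras with residue field $k$, is prorepresented by a ring of the form
\[
R=W[[y_1,\dots,y_N]]/(\rho_1,\dots,\rho_N).
\]
Its formation commutes with finite extension of $k$.
\end{lemma}
\begin{proof}
Put $L:=\bigoplus_i L_i$, with the Higgs field $\theta:=\bigoplus_i\theta_i$, and let $\calH$ be the complex
\[
[\theta,\bullet]\colon\End^0L\to\End^0L\otimes\Omega
\]
in degrees $0,1$. We claim that $H^0(X_k,\calH)=0$. Generically $\theta$ is a regular nilpotent, so a homogeneous endomorphism commuting with it is a rational multiple of some $\theta^j$. If $j=0$, it vanishes because it has trace $0$ and $p\nmid n$. If $j>0$ and it is nonzero on some component, then it gives nonzero maps $L_i\to L_{i-j}$ there for $j\leq i<n$. Summing degrees yields $d_j\leq-d_{n-j}$, contrary to Lemma~\ref{L:degrees}. This proves the claim. By Serre duality, $H^2(X_k,\calH)$ is dual to $H^0(X_k,\calH(-D))=0$. Hence $H^1(X_k,\calH)$ has dimension $N:=(n^2-1)f\chi$.

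Consider two auxiliary deformation problems: that of the connection $(\Ebar,\nabla)$ with its trivial determinant, and that of the gauge underlying $\Ebar$. By the usual computation with \v{C}ech cocycles, their infinitesimal automorphisms, deformations, and obstructions are the hypercohomology groups in degrees $0,1,2$ of
\[
\End^0\Ebar\to\End^0\Ebar\otimes\Omega\qquad\text{and}\qquad
\fraka^0_{\Ebar}\to\frakb^0_{\Ebar}\otimes\Omega,
\]
respectively. Here the subscript denotes twisting by the $\calG$-torsor.

The first complex is filtered by $\Fil^\bullet$, shifted by $1$ in degree $1$, with graded complex $\calH$. The second complex surjects onto $\Fil^0$ of the first. The kernel consists in degree $0$ of the endomorphisms of $\Ebar^\flat$ which lower the flag by one step, and in degree $1$ of the forms which lower it by two steps. Its differential is $[\nabla^\flat,\bullet]$. So the graded pieces of the kernel are the remaining summands of $\calH$.

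Thus both complexes have $H^0=H^2=0$ and $\dim H^1=N$. Both problems are therefore prorepresented by power series rings in $N$ variables over $W$, say $P$ and $S$, and deformations have no nontrivial automorphisms. Comparing tangent spaces shows that $P$ and $S$ commute with extension of $k$.

A deformation of the gauge gives two deformations of the connection, namely $E$ and $\varphi^*E^\flat$. They define two maps $P\to S$. The Frobenius structure of $\Ebar$ lifts if and only if these two deformations are isomorphic, and it then lifts uniquely. Hence $R$ is the quotient of $S$ by the $N$ differences between the two images of the variables of $P$.
\end{proof}

\begin{lemma}\label{L:traces generate}
The ring $R$ is topologically generated over $W$ by the elements $a_{x,j}$.
\end{lemma}
\begin{proof}
We must show that a deformation $E$ over $k[\epsilon]$, with $\epsilon^2=0$, is trivial if its eigenvalues lie in $k$. We view $E$ as a regular $F$-zip, and use bars for objects attached to $\Ebar$.

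By Lemma~\ref{L:chebotarev}, $(M_j,h_j)$ is generically isomorphic to $(\overline{M}_j,\overline{h}_j)\otimes k[\epsilon]$. After scaling by $k^\times$, the isomorphism reduces to the identity. The two coordinates with respect to $1,\epsilon$ then map $M_j$ onto $\overline{h}_j$-stable coherent sheaves of rational sections of $\overline{M}_j$. By Lemma~\ref{L:maximal}, $M_j\subseteq\overline{M}_j\otimes k[\epsilon]$, and by Nakayama's lemma equality holds. So the Hasse system is constant.

By Lemma~\ref{L:generic}(c), $\theta_i\in\calK_i\otimes k[\epsilon]$, so $\theta_i=(1+\epsilon\kappa_i)\overline{\theta}_i$ with $\kappa_i\in k$. Multiplying our identification of $M_j$ by $1+\epsilon s_j$ changes $\kappa_i$ by $2s_i-s_{i-1}-s_{i+1}$, where $s_0=s_n=0$. This linear map has determinant $n$, so we can arrange that all $\kappa_i=0$.

Lemma~\ref{L:generic}(b) now gives a generic isomorphism $E\cong\Ebar\otimes k[\epsilon]$ which reduces to the identity. It matches the two copies of $L_0^\vee=M_1^\vee$ over all of $X$. By Lemma~\ref{L:generated}, it extends to an isomorphism of vector bundles. It respects the other structures because it does so generically.
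\end{proof}

\begin{theorem}\label{T:finite flat}
The ring $R$ is a complete intersection, finite and flat over $W$.
\end{theorem}
\begin{proof}
Let $A$ be a quotient of $R/pR$ which is a domain. By Lemma~\ref{L:cartier}, there is a regular $F$-zip over the fraction field of $A$ whose eigenvalues are the images of the $a_{x,j}$. By Theorem~\ref{T:algebraic} these are algebraic over $k$, and they lie in $k$ because $A$ is a local domain with residue field $k$. By Lemma~\ref{L:traces generate}, $A=k$.

So $R/pR$ is artinian. The elements $\rho_1,\dots,\rho_N,p$ thus form a system of parameters of $W[[y_1,\dots,y_N]]$, and hence a regular sequence. This proves the theorem.
\end{proof}

\section{Modularity}\label{sec:modularity}

We have now produced points of $R$ in characteristic $0$, to which we can apply the Langlands correspondence.

\begin{defn}
Embed $W$ into $\overline{\QQ}_p$. Let $\calA$ be the finite set of cuspidal automorphic representations $\pi$ of $\GL(n)$ over the function field of $X$, with coefficients in $\overline{\QQ}_p$, which have trivial central character, are unramified on $U$, and have Iwahori-fixed vectors at the places in $D$. For $x\in U$ and $0<j<n$, let $T_{x,j}$ be the Hecke operator of the diagonal matrix with $j$ entries equal to a uniformizer at $x$ and the others equal to $1$. Its eigenvalues $T_{x,j}(\pi)$ are algebraic integers, since it preserves the lattice of $\ZZ$-valued cusp forms. Let $\TT\subset\prod_{\pi\in\calA}\overline{\QQ}_p$ be the $W$-algebra generated by the $T_{x,j}$.
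\end{defn}

\begin{theorem}[Abe, L. Lafforgue]\label{T:abe}
There is a bijection $\pi\mapsto\calE_\pi$ from $\calA$ to the set of isomorphism classes of irreducible overconvergent $F$-isocrystals of rank $n$ on $U$, with coefficients in $\overline{\QQ}_p$, which have unipotent local monodromy along $D$ and whose determinant is constant with Frobenius $p^{n(n-1)/2}$. The trace of the Frobenius at $x$ on $\wedge^j\calE_\pi$ is $q_x^{j(j-1)/2}T_{x,j}(\pi)$. Each $\calE_\pi$ is pure.
\end{theorem}
\begin{proof}
Apart from the condition along $D$, this is \cite[Theorem~4.2.2]{abe} after a constant twist, with purity given by \cite[Th\'eor\`eme~VII.6]{lafforgue}. The existence of Iwahori-fixed vectors is equivalent to unipotence of the local monodromy of an $\ell$-adic companion \cite[Corollaire~VII.5]{lafforgue}. Unipotence of local monodromy is shared by companions \cite[\S 2.4]{kedlaya-companions}.
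\end{proof}

Overconvergent $F$-isocrystals on $U$ with unipotent local monodromy are equivalent to logarithmic $F$-isocrystals on $(X,D)$ \cite[Theorem~6.4.5]{kedlaya-semistable}. The residues of the latter are nilpotent, because Frobenius multiplies their eigenvalues by $p$. In particular, a $W$-algebra map $R\to\overline{\QQ}_p$ gives such an object $\calE=E[p^{-1}]$, with the determinant required in Theorem~\ref{T:abe}.

\begin{lemma}\label{L:irreducible}
For every $W$-algebra map $R\to\overline{\QQ}_p$, the object $\calE$ is irreducible.
\end{lemma}
\begin{proof}
Suppose that $\calE'$ is a subobject of rank $j$ with $0<j<n$, defined over a finite coefficient field. Intersect it with $E$ at the generic points of the special fiber, and reduce. We obtain a horizontal subspace of rank $j$ in the generic fiber of $\Ebar$. It is stable under the $p$-curvature, which is a regular nilpotent, so it equals $C_{j-1}$. Since $h_j\neq0$, the map $F_j$ is generically invertible on $\det C_{j-1}$. Hence $(\wedge^j\calE',F_j)$ has generic slope $0$. Being of rank $1$, it has slope $0$ at every $x\in U$.

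So the $(\deg x)$-th iterate of $F_j$ on the fiber of $\wedge^jE$ at $x$ has a unit eigenvalue. Its reduction has rank at most $1$, so its trace is a unit. This says that $h_j$ has no zero above $U$, contrary to adequacy.
\end{proof}

\begin{lemma}\label{L:reduced}
The ring $R$ is reduced.
\end{lemma}
\begin{proof}
If not, then by flatness there is a surjection $R\otimes_WK\to K[\epsilon]$ for some finite extension $K$ of $W[p^{-1}]$. It gives a first-order deformation with constant determinant of one of the objects $\calE$, that is, an extension of the unit object by $\End^0\calE$. The group of these extensions is an extension of a subspace of the Frobenius invariants of $H^1_{\rig}(U,\End^0\calE)$ by the coinvariants of $H^0_{\rig}(U,\End^0\calE)$.

The coinvariants vanish because the invariants of $H^0_{\rig}$ do, by Lemma~\ref{L:irreducible}. By Theorem~\ref{T:abe}, $\End^0\calE$ is pure of weight $0$. So $H^1_{\rig}$ has weights at least $1$ \cite{kedlaya-weil} and has no invariants. The deformation is therefore trivial, and the $a_{x,j}$ map into $K$. This contradicts Lemma~\ref{L:traces generate}.
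\end{proof}

\begin{theorem}\label{T:modular}
Let $\Ebar$ be an adequate regular $F$-zip over $k$. There is a surjection $\TT\to R$ taking $T_{x,j}$ to $a_{x,j}$. In particular, $\Ebar$ is the reduction of a lattice in $\calE_\pi$ for some $\pi\in\calA$, and the eigenvalues of any deformation of $\Ebar$ over a finite ring $A$ define a homomorphism $\TT\to A$.
\end{theorem}
\begin{proof}
By Theorem~\ref{T:finite flat} and Lemma~\ref{L:reduced}, the $W$-algebra maps $R\to\overline{\QQ}_p$ are jointly injective. By Lemma~\ref{L:irreducible} and Theorem~\ref{T:abe}, each of them takes the $a_{x,j}$ to the $T_{x,j}(\pi)$ for some $\pi\in\calA$. So the map $\TT\to R$ is well defined. It is surjective by Lemma~\ref{L:traces generate}, since $R$ is finite over $W$.
\end{proof}

\section{Lattices in ordinary $F$-isocrystals}\label{sec:lattices}

To go in the other direction, we need a lattice of the right Hodge type in $\calE_\pi$. The coefficient field may be arbitrarily ramified, so we construct the lattice directly from the slope filtration.

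\begin{hypothesis}
In \S\ref{sec:lattices}, let $\pi\in\calA$ be \emph{ordinary}, meaning that for some $x\in U$ the $T_{x,j}(\pi)$ are all $p$-adic units. Realize $\calE:=\calE_\pi$ over a finite extension $K$ of $W[p^{-1}]$, with ring of integers $\frako$, uniformizer $\varpi$, and residue field $k'$.
\end{hypothesis}

\begin{lemma}\label{L:generic lattice}
Over some dense open subset $V$ of $U$, the convergent $F$-isocrystal $\calE|_V$ arises from a regular $F$-crystal over $\frako$.
\end{lemma}
\begin{proof}
Since the Hecke eigenvalues are integral, the Newton polygon at every closed point lies on or above the polygon with slopes $0,\dots,n-1$. Equality holds at one point, and hence on a dense open subset $V$ by semicontinuity. We may take $V$ affine with a coordinate $t$; set $\varphi(t)=t^p$. By \cite[Corollary~4.2 and Theorem~3.7]{kedlaya-notes}, $\calE|_V$ has a slope filtration with graded pieces $(\calL_i[p^{-1}],p^i\varphi)$, where $(\calL_i,\varphi)$ is a unit-root $F$-crystal of rank $1$ over $\frako$.

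Put $H_{ij}:=\Hom(\calL_j,\calL_i)$. This module carries operators $\varphi$ and $\delta$ with $\delta\varphi=p\varphi\delta$, and $H_{ij}=\bigoplus_{a=0}^{p-1}t^a\varphi(H_{ij})$. Define $\psi(\sum_at^a\varphi(w_a)):=w_0$. Since $\delta(t^a\varphi(w))=t^a\varphi((a+p\delta)w)$, the operator $\delta$ is an automorphism of $\ker\psi$.

Split the slope filtration as a filtration of modules. Frobenius and the connection then take the forms $B\mu\varphi$ and $\delta+\Gamma$, where $B-1$ and $\Gamma$ are strictly upper triangular with entries in $H_{ij}[p^{-1}]$. Changing the splitting by $b\in H_{ij}[p^{-1}]$ adds $p^{i-j}\varphi(b)-b$ to $B_{ij}$, and otherwise affects only entries further from the diagonal. For $i<j$, the operator $p^{i-j}-\psi$ is invertible on $H_{ij}[p^{-1}]$. By induction on $j-i$, we may thus arrange that
\[
\psi(B_{ij})=0\qquad(i<j).
\]
Put $\Theta:=p\Gamma^\flat$. Horizontality of Frobenius is the equation $\delta B+\Gamma B=B\varphi(\Theta)$, or
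\begin{equation}\label{eq:horizontal}
\delta B_{ij}+p^{j-i-1}\Theta_{ij}-\varphi(\Theta_{ij})=\sum_{i<l<j}\bigl(B_{il}\varphi(\Theta_{lj})-p^{l-i-1}\Theta_{il}B_{lj}\bigr).
\end{equation}

We claim that if the entries $\Theta_{i-1,i}=\Gamma_{i-1,i}$ are integral, then so are $B$ and $\Theta$. We induct on $j-i$, so that the right side of \eqref{eq:horizontal} is integral. If $j-i\geq2$, applying $\psi$ shows that $\Theta_{ij}-p^{j-i-1}\psi(\Theta_{ij})$ is integral, and hence so is $\Theta_{ij}$. In all cases it follows that $\delta B_{ij}$ is integral, and hence so is $B_{ij}$. This proves the claim.

We are free to multiply each $\calL_i$ by a power of $\varpi$, and so to make the $\Gamma_{i-1,i}$ integral. Suppose that $\Gamma_{l-1,l}=0$. Then they remain integral when we multiply $\calL_l,\dots,\calL_{n-1}$ by any one power of $\varpi$. By the claim, $B_{ij}=\Gamma_{ij}=0$ for $i<l\leq j$, so $\calE|_V$ is decomposable. This is impossible, as $\calE$ is irreducible and restriction to convergent $F$-isocrystals on $V$ is fully faithful \cite[Theorem~5.3]{kedlaya-notes}.

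We may thus scale the $\calL_i$ so that each $\Gamma_{i-1,i}$ is integral and nonzero modulo $\varpi$. By \eqref{eq:horizontal} it is fixed by $\psi$, so it is nonzero modulo $\varpi$ on every component. Now $E:=\bigoplus_i\calL_i$ and $E^\flat:=\bigoplus_ip^{-i}\calL_i$ form a regular $F$-crystal, once we rescale the trivialization of $\det\calE$ to generate $\bigotimes_i\calL_i$.
\end{proof}

\begin{theorem}\label{T:lattice}
The lattices of Lemma~\ref{L:generic lattice} extend to vector bundles $E\subset E^\flat$ on $X_\frako$, inside the logarithmic extension of $\calE$, with the following properties.
\begin{enumerate}
\item[(a)]
The connection, the $p$-connection, the trivialization of $\det E$, the isomorphisms $F\colon\varphi^*E^\flat\cong E$, and the maps $\beta_j$ and $F_j$ all extend.
\item[(b)]
Put $E':=E/\varpi E$, and extend its flag $\Fil^\bullet$ from $V$ by saturation. Then the Kodaira--Spencer maps $\theta'_i$ and the Hasse invariants $h'_j$ extend over $X_{k'}$. The resulting Hasse system $(M'_j,h'_j)$ has eigenvalues $T_{x,j}(\pi)\bmod\varpi$ for all $x\in U$.
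\item[(c)]
If each $F_j\bmod\varpi$ is nowhere zero, then $E$ is a regular $F$-crystal on all of $X$.
\end{enumerate}
\end{theorem}
\begin{proof}
The logarithmic extension is a vector bundle on $X_K$. Let $E$ and $E^\flat$ consist of its sections which lie in the given lattices at the generic points of the special fiber. These are reflexive coherent sheaves on a regular scheme of dimension $2$, hence vector bundles. A map of vector bundles defined after inverting $p$ is integral as soon as it is so at these generic points. This gives (a).

For (b), Griffiths transversality extends by saturation, so the $\theta'_i$ extend. The map $F_j\bmod\varpi$ factors through the quotient $\varphi^*M'_j$ of $\varphi^*\wedge^jE'$, because it does so generically. Composing with $\wedge^jE'\to M'_j$ gives the extension of $h'_j$. The factorization also shows that the iterates of $F_j\bmod\varpi$ and of $h'_j$ have the same traces.

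In (c), the $\beta_j$ are nowhere zero modulo $\varpi$. So the $j\times j$ minors of $E\to E^\flat$ generate the ideal $(p^{j(j-1)/2})$ for $j=1,\dots,n$. Locally some entry of this matrix is a unit, and row and column operations bring it to the form $1\oplus pG$, where $G$ has the same property in size $n-1$. By induction, $E$ and $E^\flat$ are locally in relative position $\mu$. Together with (a), this proves (c).
\end{proof}

\section{The Hecke algebra}

We can now show that every cusp form with the eigenvalues of $\Ebar$ is accounted for by $R$.

\begin{lemma}\label{L:compare}
Let $(M_j,h_j)$ be a Hasse system over $k$ in which the zeros of the $h_j$ have order at most $p-2$ and lie above $U$. Assume either that the system is separated, or that each $N_i\otimes\Omega$ has degree $0$. Let $\pi\in\calA$ have Hecke eigenvalues reducing to the $a_{x,j}$. Then $\pi$ is ordinary and, with notation as in Theorem~\ref{T:lattice}, there is a generic isomorphism of Hasse systems over $k'$ under which
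\[
M'_j\subseteq M_j\otimes k',\qquad\theta'_i\in\calK_i\otimes k'.
\]
\end{lemma}
\begin{proof}
Almost all of the $a_{x,j}$ are nonzero, so $\pi$ is ordinary. We may assume $k'=k$. Lemma~\ref{L:chebotarev} gives a generic isomorphism, and Lemma~\ref{L:maximal} shows that $M'_j=M_j(-u_j)$ for effective divisors $u_j$; put $u_0=u_n=0$. Then $\theta'_i$ is a nonzero section of
\[
N_i\otimes\Omega(u_{i-1}-2u_i+u_{i+1})
\]
satisfying $\calC(r_i\theta'_i)=\theta'_i$. We must show that it is regular as a section of $N_i\otimes\Omega$.

If each $N_i\otimes\Omega$ has degree $0$, then $\deg u_j$ is a convex function of $j$, and so all of the $u_j$ vanish.

Suppose instead that the system is separated. By Lemma~\ref{L:no poles}, $\theta'_i$ has no pole on $D$. If it has a pole above $x\in U$, then $u_j$ is nonzero above $x$ for some $j\in\{i-1,i+1\}$. The divisor $\divisor h'_j=\divisor h_j+\varphi^*u_j-u_j$ then has positive degree above $x$. The two systems have the same eigenvalues at $x$, so $a_{x,j}=0$. Thus $h_j$ has a zero above $x$, and by separatedness $h_i$ has none. This contradicts Lemma~\ref{L:no poles}.
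\end{proof}

\begin{theorem}\label{T:R=T}
Let $\Ebar$ be an adequate regular $F$-zip over $k$ with deformation ring $R$, and let $\frakm$ be the maximal ideal of $\TT$ defined by its eigenvalues. Assume either that $\Ebar$ is an oper, or that its Hasse system is separated (as is always the case for $n=2$). Then the map
\[
\TT_\frakm\longrightarrow R,\qquad T_{x,j}\longmapsto a_{x,j}
\]
is an isomorphism. In particular, $\TT_\frakm$ is a complete intersection, and $\TT_\frakm/p\TT_\frakm$ classifies the deformations of $\Ebar$ as a regular $F$-zip.
\end{theorem}
\begin{proof}
The map is surjective by Theorem~\ref{T:modular}. The ring $\TT_\frakm$ embeds into a product of copies of $\overline{\QQ}_p$, indexed by those $\pi\in\calA$ whose Hecke eigenvalues reduce to the eigenvalues of $\Ebar$. So it suffices to show that each such $\pi$ comes from a point of $R$. For this we may enlarge $K$ and $k$, and assume $k=k'$.

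Take $E$ and $E'$ as in Theorem~\ref{T:lattice}. By Lemma~\ref{L:compare} and adequacy, $\theta'_i=\kappa_i\theta_i$ for some $\kappa_i\in k^\times$. Scaling the inclusions $M'_j\subseteq M_j$ by constants $s_j$ multiplies $\kappa_i$ by $s_i^2/(s_{i-1}s_{i+1})$. This is an isogeny of tori, so after enlarging $k$ we may assume that all $\kappa_i=1$. Lemma~\ref{L:generic}(b) then identifies $E'$ with $\Ebar$ generically, as regular $F$-zips.

Under this identification, $L_0^\vee=M_1^\vee\subseteq(M'_1)^\vee\subseteq(E')^\vee$. By Lemma~\ref{L:generated}, $\Ebar^\vee\subseteq(E')^\vee$. Both bundles have trivial determinant, so $E'=\Ebar$. The map $F_j\bmod\varpi$ therefore coincides with the map $F_j$ of $\Ebar$, which is nowhere zero. By Theorem~\ref{T:lattice}(c), $E$ is a regular $F$-crystal. Its reduction has the same underlying bundle as $\Ebar$ and agrees with it generically, so it is $\Ebar$. Hence $E$ defines the required map $R\to\frako$.
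\end{proof}

\section{Examples}\label{sec:examples}

We finish by checking adequacy in several situations.

\begin{cor}\label{C:opers}
Suppose that $p>(n+1)^2/4$. Then every regular $F$-zip over $k$ which is an oper is adequate, and satisfies $\TT_\frakm\cong R$.
\end{cor}
\begin{proof}
We have $e_i=0$ and $d_j=j(n-j)\chi/2>0$. By Lemmas~\ref{L:degrees} and~\ref{L:multiplicity one}, it remains only to bound the order of $h_j$ at a point $z\notin D$. Let $\tau$ be a uniformizer at $z$ and let $\lambda$ generate $L_0^\vee$. Solving for the first $p$ Taylor coefficients gives a local basis $v_1,\dots,v_j$ of $C_{j-1}$ with $\nabla v_l\equiv0\pmod{\tau^{p-1}}$. Put $w_l:=\lambda(v_l)$.

The first $j$ derivatives of $\lambda$, starting with $\lambda$ itself, form a basis of $(\Ebar/\Fil^j)^\vee$. So up to a unit, $h_j$ is congruent modulo $\tau^{p-j+1}$ to the Wronskian of the $w_l$. The first $n$ derivatives form a basis of $\Ebar^\vee$. So after a constant change of basis, the $w_l$ have distinct orders $m_l\leq n-1$. Their Wronskian has order $\sum_lm_l-j(j-1)/2\leq j(n-j)$, since the Vandermonde determinant of the $m_l$ is prime to $p$. By hypothesis $j(n-j)<p-j$. Hence $\ord_zh_j\leq j(n-j)\leq p-2$.
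\end{proof}

\begin{cor}
Suppose that $n=2$ and $p>5\chi$. Then every regular $F$-zip over $k$ for which $h_1$ has a zero and $\theta_1$ has no zero on $D$ is adequate, and satisfies $\TT_\frakm\cong R$.
\end{cor}
\begin{proof}
Drop the subscripts, so that $d\geq1$ and $e=\chi-2d$ on each component. In a local basis adapted to $\Fil^\bullet$, a horizontal generator of $C_0$ has coordinates $(h,\gamma)$, with $dh+\alpha h+\gamma\theta=0$ for some regular form $\alpha$. At a zero $z$ of $h$, the function $\gamma$ is a unit, so $\ord_zh\leq\ord_z\theta+1\leq\chi-1$. This gives Definition~\ref{D:adequate}(b).

On each component, $h$ has at least $p-d$ zeros with multiplicity, and at most $2e$ of them lie at zeros of $\theta$. The others are simple. Since $p-d-2e>2g-2+2e$, Lemma~\ref{L:multiplicity one} applies.
\end{proof}

\begin{cor}\label{C:criterion}
Suppose that $p>n^2\chi$. Take a Hasse system over $k$ such that each $h_j$ has a zero, and $h_1\cdots h_{n-1}$ has simple zeros, none of them on $D$. Call it \emph{modular} if its eigenvalues are the reductions of the Hecke eigenvalues of some $\pi\in\calA$.
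\begin{enumerate}
\item[(a)]
Suppose that each $\calK_i$ contains an element $\theta_i$ which does not vanish on $D$ or at any zero of $h_i$. Then the system comes from an adequate regular $F$-zip, and so is modular. If it is also separated, then $\TT_\frakm\cong R$.
\item[(b)]
If the system is separated and modular, then each $\calK_i$ is nonzero.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), Lemma~\ref{L:construct} gives a regular $F$-zip. Definition~\ref{D:adequate}(a) holds by assumption, and Definition~\ref{D:adequate}(b) holds by Lemma~\ref{L:degrees}. On each component, the number of zeros of $h_i$ is at least
\[
p-n^2\chi/8>(2n-1)\chi\geq2g-2+2e_i,
\]
and each of them is a double pole of $r_i$. So $\calK_i=k\theta_i$ by Lemma~\ref{L:multiplicity one}. Now apply Theorems~\ref{T:modular} and~\ref{T:R=T}. Part (b) follows from Lemma~\ref{L:compare}.
\end{proof}

\begin{example}\label{E:four points}
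We verify the statement made in the introduction. Take $n=2$ and $X=\PP^1_{\FF_p}$, let $D$ be the divisor of zeros of $Q$, and take $k$ large. A form $h$ as in the introduction defines a Hasse system with $M_1=\calO(-1)$. The bundle $N_1\otimes\Omega$ is trivial, with generator $dt/Q\in\calK_1$. Lemma~\ref{L:construct} gives an oper, and Corollary~\ref{C:opers} gives a maximal ideal $\frakm$ with $\TT_\frakm\cong R$. By Lemmas~\ref{L:chebotarev} and~\ref{L:maximal}, distinct forms $h$ give distinct ideals.

Conversely, suppose that $T_{x,1}(\pi)$ is a unit for some but not all $x\in U$, and apply Theorem~\ref{T:lattice}. Since $h'_1$ has a zero and $\theta'_1\neq0$, we have $\deg M'_1=-1$, and $\theta'_1$ is an isomorphism. The map $\varphi^*M'_1\to E'$ induced by $F_1$ is horizontal, and the residues are nilpotent, so its zeros have order divisible by $p$. As $h'_1$ has degree $p-1$, there are no such zeros. So $E'$ is a regular $F$-zip and an oper. By Lemma~\ref{L:generic} and the proof of Corollary~\ref{C:opers}, its Hasse invariant is a form $h$ of the stated kind.
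\end{example}

\end{document}
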